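# Hölder continuity of Lyapunov exponents at criticality: a sharp arithmetic criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lyapunov exponents of analytic one-frequency cocycles are shown to be locally Hölder continuous, in every dimension and with no positivity or gap assumption, when the partial quotients of the frequency are bounded on average. The integrated density of states of every analytic one-frequency Schrödinger operator is then Hölder at all energies, including the critical ones. The arithmetic condition is also necessary, already for the critical almost Mathieu operator. Its integrated density of states is therefore Hölder for the golden mean, and is not Hölder for almost every frequency.

## 1. Introduction

### Notation

Let $\alpha\in(0,1)$ be irrational, with partial quotients $a_j$ and convergents $p_k/q_k$, where $q_0=1$. Put $S_k=a_1+\dots+a_k$. The recursion for $q_k$ gives
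$$2^{(k-1)/2}\le q_k,\qquad S_k\le q_k\le\prod_{j\le k}(1+a_j)\le e^{S_k}.\tag{1}$$

Let $\mathcal A_r$ be the space of bounded holomorphic $1$-periodic maps from $\{|\operatorname{Im}z|<r\}$ to complex $d\times d$ matrices. Invertibility is not assumed. We write $\|A\|_r$ for the supremum of the operator norm on the strip, and $\|A\|_0$ for its supremum on $\mathbb R$. For periodic $u$, put $\langle u\rangle(y)=\int_0^1u(x+iy)\,dx$. This mean is convex in $y$ when $u$ is subharmonic.

For a frequency $\beta\in\mathbb R$, set
$$A_n(z)=A(z+(n-1)\beta)\cdots A(z),\qquad L(y)=\lim_n\tfrac1n\langle\log\|A_n\|\rangle(y).$$
The limit is also the infimum, and it is convex in $y$. The top Lyapunov exponent is $L(\beta,A)=L(0)$. We write $A^B(z)=B(z+\beta)A(z)B(z)^{-1}$.

For real-analytic $v:\mathbb R/\mathbb Z\to\mathbb R$, consider
$$(\mathcal H_x\psi)_n=\psi_{n+1}+\psi_{n-1}+v(x+n\alpha)\psi_n .$$
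Let $\Sigma$ be its spectrum and $\mathcal N$ its integrated density of states (IDS). Let $\mathcal L(E)$ be the exponent of the cocycle $\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}$. An energy is *critical* if $L(0)=0$ but $L(y)>0$ for $y\neq0$. For the *critical almost Mathieu operator*, $v(x)=2\cos2\pi x$, every energy in $\Sigma$ is critical [A1].

### Previous results

* **Positive exponent.** Goldstein and Schlag [GS] proved that $\mathcal L$ and $\mathcal N$ are Hölder where $\mathcal L>0$, for almost every $\alpha$. You–Zhang [YZ] and Han–Schlag [HS] reached weakly Liouville frequencies. See Ye–You [YY] for the optimal exponents.
* **Subcritical energies.** Here the IDS is $\frac12$-Hölder for Diophantine $\alpha$, by almost reducibility [AJ, A2].
* **General cocycles.** Duarte and Klein [DK1] proved Hölder continuity assuming gaps in the Lyapunov spectrum. Powell [P] proved a weak-Hölder estimate jointly in the frequency, for $d=2$ and assuming a gap.
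* **No gap assumption.** The exponents are continuous (Bourgain–Jitomirskaya [BJ], Avila–Jitomirskaya–Sadel [AJS]), and the IDS is log-Hölder (Craig–Simon [CS]). To my knowledge, only moduli of logarithmic type were known in general at critical energies.
* **The critical almost Mathieu operator.** One always has $\dim_H\Sigma\le\frac12$ [BJK]. The dimension is zero for exponentially Liouville $\alpha$ [ALSZ], which excludes Hölder continuity there. It is positive for certain frequencies with large partial quotients [HLQZ], and for almost every $\alpha$ by Qu–Wang [QW]. The proof in [QW] needs a positive density of partial quotients $\ge2048$. Neither result covers the golden mean.

### New results

**Theorem A.** *For irrational $\alpha$, the following are equivalent.*

1. *$\sup_k S_k/k<\infty$.*
2. *For all $d$ and $\delta$, the map $A\mapsto L(\alpha,A)$ is Hölder near every $A\in\mathcal A_\delta$ at which it is finite.*
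3. *The IDS is Hölder on $\mathbb R$ for every real-analytic $v$.*
4. *The IDS of the critical almost Mathieu operator is Hölder.*

Exterior powers extend statement 2 to all finite Lyapunov exponents. Statement 1 holds for every frequency of bounded type, and fails for almost every frequency [K]. So the almost-everywhere theorem of [GS] is false without its positivity hypothesis. The same arithmetic condition occurs for Sturmian potentials [IRT]; see also [M].

The positive part of Theorem A follows from two estimates that hold for every irrational $\alpha$.

**Theorem B.** *Let $0<\delta\le1$, $k\ge1$ and $|\beta-\alpha|\le q_k^{-2}$. Let $A\in\mathcal A_\delta$ have $L=L(\beta,A)>-\infty$, and put $b=\log\|A\|_\delta-L$ and $r=\delta/q_k$. There is $B$ with $B^{\pm1}\in\mathcal A_r$ such that*
$$\|B\|_r\|B^{-1}\|_r\le e^{CS_k},\qquad \|A^B\|_r\le e^{L+C/q_k},$$
*where $C=C_d(1+b/\delta)$ and $C_d$ depends only on $d$. In particular,*
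$$\|A_n\|_r\le\exp\big(nL+Cn/q_k+CS_k\big)\qquad(n\ge0).\tag{2}$$

**Theorem C.** *Let $0<\delta\le1$, $b\ge0$ and $L_b=\max(L,-b)$. There is $C=C(d,\delta,b)$ such that, for all irrational $\alpha,\beta$, all $k\ge1$, and all $A,A'\in\mathcal A_\delta$ of norm at most $e^b$,*
$$|\alpha-\beta|+\|A-A'\|_0\le e^{-CS_k}\quad\Longrightarrow\quad|L_b(\alpha,A)-L_b(\beta,A')|\le C/q_k .$$

**Corollary D.**

* *Suppose $\sup S_k/k<\infty$. Every analytic cocycle with $L>-\infty$ satisfies $\|A_n\|_0\le Cn^Ce^{nL}$ for $n\ge1$, and $\dim_H\Sigma>0$ for every real-analytic $v$. This includes the critical almost Mathieu operator at the golden mean.*
* *For almost every $\alpha$, every real-analytic $v$ and every $\kappa>0$, the IDS has modulus of continuity $C\exp\big(-\log(1/\varepsilon)/(\log\log(1/\varepsilon))^{1+\kappa}\big)$ for small $\varepsilon$.*

The Hölder exponents obtained are small, and I make no attempt to optimize them.

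### Method

The starting point is the scheme of Duarte and Klein [DK2], which develops that of [GS]. Uniform deviation estimates and the Avalanche Principle, applied to exterior powers, give a rate of convergence that is uniform in the cocycle. That rate becomes a modulus of continuity.

Their scheme needs a gap between Lyapunov exponents. We run it at a finite-scale gap found by pigeonholing. As in [AJS], complex phases remove the exceptional sets.

One such step only improves the excess growth rate by a constant factor. The new ingredient is a holomorphic change of frame, obtained by spectral factorization of a Lyapunov norm, which turns this gain into a bound on the cocycle itself. The step can then be repeated on a strip of half the width, with the same constants.

## 2. Three tools

The first tool is the lower bound in the Avalanche Principle of [GS, DK2]. We include the usual cone argument. Let $\sigma_2$ denote the second singular value, with $\sigma_2=0$ in dimension one.

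**Lemma 1.** *Let $0<\rho\le1$, and let $M_0,M_1,\dots$ be nonzero complex square matrices with*
$$\sigma_2(M_j)\le\tfrac{\rho^2}{100}\|M_j\|,\qquad\|M_{j+1}M_j\|\ge\rho\|M_{j+1}\|\|M_j\|.$$
*Then $\|M_{l-1}\cdots M_0\|\ge(\rho/2)^l\prod_{j<l}\|M_j\|$.*

*Proof.* Normalize $\|M_j\|=1$. Write $M_j=w_jv_j^*+R_j$ with unit vectors $v_j,w_j$ and $\|R_j\|\le\rho^2/100$. Then $|v_{j+1}^*w_j|\ge0.9\rho$.

Let $\xi_0=v_0$, $\xi_{j+1}=M_j\xi_j$ and $c_j=|v_j^*\xi_j|$. Suppose $|\xi_j|\le4c_j/\rho$, which holds for $j=0$. Then $|R_j\xi_j|\le\rho c_j/25$, so $|\xi_{j+1}|\le2c_j$ and $c_{j+1}\ge\rho c_j/2$. The supposition therefore propagates, and $|\xi_l|\ge c_l\ge(\rho/2)^l$. ∎

The second tool is a deviation estimate with no exceptional set. Call $q$ *admissible* for $\beta$ if $|\beta-p/q|\le2/q^2$ for some $p$ coprime to $q$.

**Lemma 2.** *There is an absolute constant $C_0$ with the following property. Consider $\nu$ functions $u=\log\|M\|$, with $M\in\mathcal A_r$ of any size and $\|M\|_r\le1$. Let $q$ be admissible and $C_0\nu/(qr)\le\eta<1$. Then each of the intervals $\pm(r/2,3r/4)$ contains a $y$ such that, for all these functions and all $x$,*
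$$(1+\eta)\langle u\rangle(y)\le\frac1q\sum_{j=0}^{q-1}u(x+j\beta+iy)\le(1-\eta)\langle u\rangle(y).$$

*Proof.* Discard the trivial cases $u\equiv0$ and $u\equiv-\infty$. The function $\phi=-\langle u\rangle$ is nonnegative and concave on $(-r,r)$. Hence $\phi(y)\ge\frac18\sup\phi>0$ for $|y|\le3r/4$.

By the Riesz decomposition, subharmonic functions satisfy the standard estimate
$$\int_{D_{\varrho/2}}|\nabla u|\le C\varrho^{-1}\int_{D_\varrho}|u|$$
on concentric discs. Take $\varrho=r/4$ and integrate over centres in $[0,1]\times(-3r/4,3r/4)$. With $V(y)=\int_0^1|\partial_xu|\,dx$, this gives $\int_{-3r/4}^{3r/4}V\le C\sup\phi$, and hence $\int_{-3r/4}^{3r/4}V/\phi\le C$.

Sum over the $\nu$ functions. Each of the two intervals then contains a $y$ with $V(y)\le C\nu\phi(y)/r$ for all of them. We may choose the line to avoid the zeros of every $M$, so that each $u$ is Lipschitz on it.

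Now apply the Denjoy–Koksma argument on this line. The intervals $I_j$ of length $1/q$ centred at $x+jp/q$ tile the circle. The concentric intervals $I_j'$ of length $4/q$ cover it four times, and $x+j\beta\in I_j'$. Thus $u(x+j\beta+iy)$ differs from the mean of $u$ over $I_j$ by at most $\int_{I_j'}|\partial_xu|$. So the average differs from $\langle u\rangle(y)$ by at most $4V(y)/q$. ∎

The third tool is the Wiener–Masani factorization theorem [WM], in the following standard form. If $H$ is a measurable Hermitian matrix function on the unit circle with $cI\le H\le CI$ and $c>0$, then $H=B^*B$ almost everywhere, for some $B$ such that $B$ and $B^{-1}$ are bounded and holomorphic in the disc.

We combine it with the maximum principle: a bounded holomorphic matrix function on a strip is bounded by the essential supremum of its boundary norm.

**Lemma 3.** *Let $H$ be continuous, positive definite and $1$-periodic on the lines $\operatorname{Im}z=\pm r$. There is $B$, with $B^{\pm1}$ bounded and holomorphic between the lines, such that $B^*B=H$ almost everywhere on them. It is unique up to a constant unitary left factor. In particular, $B(z+1)=UB(z)$ for a constant unitary $U$.*

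*Proof.* For existence, map the strip conformally to the disc. If $B_1,B_2$ are two factors, then $W=B_2B_1^{-1}$ and $W^{-1}$ are contractions by the maximum principle. So $W^*=W^{-1}$ is holomorphic, and $W$ is a constant unitary. Finally, $B(z+1)$ is a factor whenever $B(z)$ is. ∎

## 3. One step without a gap

**Proposition 4.** *There are integers $N,Q\ge2$, depending only on $d$, with the following property. Suppose that $A\in\mathcal A_r$, $\|A\|_r\le1$ and $L(0)\ge-\lambda$, where $\lambda\ge r$. If $q$ is admissible and $qr\ge Q$, then*
$$\frac1{Nq}\log\|A_{Nq}\|_{r/2}\le\sup_{|y|<r}L(y)+\frac\lambda8 .$$

*Proof.* Set
$$\kappa=\frac1{8d},\quad\theta=\frac\kappa{10},\quad m_0=\frac{9d}\theta,\quad m_{i+1}=(2m_i+3)!,\quad J=\frac{3d^2}\theta,\quad N=m_J,$$
and take $Q\ge\max(C_0dNm_0,\,3/\theta)$. Convexity and $L(\cdot)\le0$ give $L(y)\ge-2\lambda$.

Apply Lemma 2, with $\eta=1/m_0$, to the functions
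$$u_t^s=\log\|\wedge^sA_{tq}\|,\qquad 1\le s\le d,\quad 1\le t\le N.$$
Fix either of the two resulting lines $\operatorname{Im}z=y$, and put $F_t^s=\langle u^s_t\rangle(y)$.

A product of contractions has norm at most that of any block of consecutive factors. Hence $u^s_{t+1}(z-j\beta)\le u_t^s(z)\le u^s_{t-1}(z+j\beta)$ for $0\le j<q$. Averaging in $j$ shows that, everywhere on the line,
$$(1+\eta)F^s_{t+1}\le u_t^s\le(1-\eta)F^s_{t-1}\qquad(2\le t<N).\tag{3}$$

*Choice of scale.* The numbers
$$\ell_i^s=\max\Big(-3d,\ \frac{F^s_{m_i}}{m_iq\lambda}\Big)\in[-3d,0]$$
are nonincreasing in $i$, by subadditivity. Their sum over $s$ drops by at most $3d^2$ in total. So there is $i<J$ with $\ell_{i+1}^s\ge\ell_i^s-\theta$ for all $s$.

Write $\ell^s=\ell^s_i$, $\ell^0=0$, $u^0_t=0$, $n=m_i+1$ and $X=nq\lambda$. Note that $\theta X\ge3$. The upper bound in (3) gives
$$u_n^s\le(1-\eta)(1-1/n)X\ell^s\le X(\ell^s+\theta).\tag{4}$$

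Suppose that $\ell^s>-3d+\theta$, so that $\ell^s_{i+1}$ is not truncated. For $t\in\{n,2n\}$, the integer $t+1$ divides $m_{i+1}$. Hence $F^s_{t+1}\ge(t+1)q\lambda(\ell^s-\theta)$. The lower bound in (3) then gives
$$u_n^s\ge X(\ell^s-2\theta),\qquad u_{2n}^s\ge2X(\ell^s-2\theta).\tag{5}$$

*Choice of exterior power.* Let $s\in\{1,\dots,d\}$ maximize $\Phi(s)=\ell^s-s\ell^1+\kappa s(s-1)$. Since $\Phi(0)=\Phi(1)=0$, we get
$$\ell^s\ge s\big(\ell^1-\kappa(d-1)\big),\qquad 2\ell^s-\ell^{s-1}-\ell^{s+1}\ge2\kappa\quad\text{if }s<d.\tag{6}$$
As $\ell^1\ge L(y)/\lambda\ge-2$, we have $\ell^s>-3d+\theta$. So (5) applies to this $s$.

*Avalanche.* For $z$ on the line, let $M_j=\wedge^sA_{nq}(z+jnq\beta)$. By (4) and (5),
$$\|M_{j+1}M_j\|\ge\rho\|M_{j+1}\|\|M_j\|,\qquad\rho=e^{-6\theta X}.$$
If $s<d$, then (4)–(6) give
$$\log\frac{\|M_j\|}{\sigma_2(M_j)}=2u_n^s-u_n^{s-1}-u_n^{s+1}\ge(2\kappa-6\theta)X=14\theta X\ge\log\frac{100}{\rho^2}.$$
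If $s=d$, then $\sigma_2(M_j)=0$. In both cases Lemma 1 yields $\log\|\wedge^sA_{lnq}(z)\|\ge lX(\ell^s-9\theta)$ for all $l$.

Since $\|\wedge^sM\|\le\|M\|^s$, it follows that $sL(y)\ge\lambda(\ell^s-9\theta)$. Together with (4) and (6), this gives
$$u_n^1\le X\big(L(y)/\lambda+10\theta+\kappa(d-1)\big)=nq\big(L(y)+\lambda/8\big).$$
As $n$ divides $N$, we obtain $\log\|A_{Nq}\|\le Nq(L(y)+\lambda/8)$ on the line. This holds on both lines, and the maximum principle completes the proof. ∎

## 4. Change of frame and iteration

**Lemma 5.** *Let $A\in\mathcal A_{2r}$ and $\mu>0$, with $\|A\|_r\le e^\mu$ and $\|A_n\|_r\le\frac12$. There is $B$ with $B^{\pm1}\in\mathcal A_r$ such that*
$$\|B\|_r\|B^{-1}\|_r\le2e^{n\mu+2\pi r},\qquad\|A^B\|_r\le e^{2\pi r}.$$

*Proof.* On the lines $\operatorname{Im}z=\pm r$, define
$$H=I+(e^{2\mu}-1)\sum_{j\ge0}A_j^*A_j .$$
Since $\|A_{ln+j}\|\le2^{-l}e^{j\mu}$, we have $H\ge I$ and $\|H\|\le1+\frac43(e^{2n\mu}-1)\le4e^{2n\mu}$. Moreover,
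$$A(z)^*H(z+\beta)A(z)=H(z)+A(z)^*A(z)-e^{2\mu}I\le H(z).$$

Let $B_0$ be the factor of $H$ from Lemma 3. Then
$$\|B_0\|\le2e^{n\mu},\qquad\|B_0^{-1}\|\le1,\qquad\|A^{B_0}\|\le1$$
almost everywhere on the boundary, and therefore throughout the strip.

Write $B_0(z+1)=e^{iY}B_0(z)$ with $Y$ Hermitian and $\|Y\|\le\pi$. Then $B(z)=e^{-izY}B_0(z)$ is periodic. The stated bounds follow from $\|e^{\pm izY}\|\le e^{\pi r}$. ∎

**Proof of Theorem B.** Divide $A$ by $e^L$, so that $L(0)=0$ and $\|A\|_\delta=e^b$. Convexity gives $L(y)\le b|y|/\delta$, and bounded conjugacies do not change $L(y)$. The integers $q_1,\dots,q_k$ are admissible for $\beta$. Put $K=8(b/\delta+\pi)$.

For $r=\delta,\delta/2,\delta/4,\dots$ we construct a conjugate $G\in\mathcal A_r$ of $A$ with
$$\|G\|_r\le e^{Kr}.\tag{7}$$
For $r=\delta$, take $G=A$.

Suppose that (7) holds and $q_kr\ge Q$. Let $i$ be minimal with $q_ir\ge Q$. Then $1\le i\le k$. Put $n=Nq_i$. Proposition 4, applied to $e^{-Kr}G$ with $\lambda=Kr$, gives
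$$\tfrac1n\log\|G_n\|_{r/2}\le br/\delta+Kr/8\le Kr/4.$$

So the $n$-th iterate of $e^{-3Kr/8}G$ has norm at most $e^{-nKr/8}\le\frac12$ on the strip of half-width $r/2$. Apply Lemma 5 there, with $\mu=Kr$. It produces a conjugate of $G$ of norm at most $e^{3Kr/8+\pi r}\le e^{Kr/2}$. This is (7) for $r/2$. The conjugacy $B$ used in this step satisfies
$$\log\big(\|B\|_{r/2}\|B^{-1}\|_{r/2}\big)\le\log2+nKr+\pi r\le2NKq_ir.\tag{8}$$

Stop at the first $r$ with $q_kr<Q$. Then $r\ge\delta/q_k$ and $\|G\|_r\le e^{KQ/q_k}$.

The values of $r$ that use a given index $i$ are less than $Q/q_{i-1}$, so their sum is at most $2Q/q_{i-1}$. Since $q_i/q_{i-1}\le2a_i$, the bounds (8) add up to at most $8NKQS_k$. The product of the conjugacies is the required $B$. ∎

**Proof of Theorem C.** Replace $A,A'$ by $A\oplus e^{-b}$ and $A'\oplus e^{-b}$. By ergodicity, their exponents are $L_b(\alpha,A)$ and $L_b(\beta,A')$. So we may assume that both exponents are at least $-b$.

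If $C\ge2$, then $|\alpha-\beta|\le q_k^{-2}$ by (1). Theorem B then applies to both cocycles, with a constant $C_1(d,\delta,b)$.

Let $B$ be the conjugacy for $(\alpha,A)$. By Cauchy's estimate and (1), for $C$ large,
$$\big\|B(\cdot+\beta)A'B^{-1}-B(\cdot+\alpha)AB^{-1}\big\|_0\le e^{C_1S_k}\Big(\frac{e^bq_k}{\delta}|\alpha-\beta|+\|A-A'\|_0\Big)\le\frac{e^{-b}}{q_k}.$$
Hence $L(\beta,A')\le L(\alpha,A)+(C_1+1)/q_k$. Using the conjugacy for $(\beta,A')$ gives the reverse inequality. ∎

**Proof of 1 ⇒ 2 ⇒ 3 ⇒ 4 in Theorem A.** Suppose $S_k\le Mk$. For a small distance $\varepsilon$, apply Theorem C with $k=\lfloor\log(1/\varepsilon)/(CM)\rfloor$. By (1), $L_b$ is Hölder with exponent $\log2/(2CM)$. Taking $b$ large gives statement 2.

Statement 2 makes $\mathcal L$ Hölder on compact subsets of $\mathbb C$. The Thouless formula $\mathcal L(E)=\int\log|E-E'|\,d\mathcal N(E')$ gives, for real $E$,
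$$\mathcal L(E+i\varepsilon)-\mathcal L(E)=\frac12\int\log\Big(1+\frac{\varepsilon^2}{(E-E')^2}\Big)\,d\mathcal N(E').\tag{9}$$
The right side is at least $\frac{\log2}2\big(\mathcal N(E+\varepsilon)-\mathcal N(E-\varepsilon)\big)$. This proves statement 3, of which statement 4 is a special case. ∎

**Proof of Corollary D.** For the growth bound, take $k\ge1$ minimal with $q_k\ge n$ in (2). The dimension bound is the mass distribution principle applied to $d\mathcal N$.

For almost every $\alpha$ one has $S_k=O(k(\log k)^{1+\kappa/2})$ [K]. The last claim follows from this, Theorem C, (1) and (9). ∎

## 5. The arithmetic condition is necessary

We prove 4 ⇒ 1. Let $v(x)=2\cos2\pi x$ and $E_0=\max\Sigma$, and let $A$ be the Schrödinger cocycle at $E_0$ with frequency $\alpha$. We use two properties of $A$.

The first is the formula
$$L(y)=2\pi|y|,\tag{10}$$
which holds at every energy in $\Sigma$ ([BJ] for $y=0$, and [A1, Appendix A] in general).

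The second concerns $e_1=(1,0)^T$.

> **(O)** For real $x$, the lines $[A_n(x)^{-1}e_1]$, $n\ge1$, form a monotone sequence in an affine chart of $\mathbb{RP}^1$.

To see this, let $P_n(x)=\det(E_0-\mathcal H_x|_{[0,n-1]})$, with $P_0=1$ and $P_{-1}=0$. By strict interlacing, all eigenvalues of these restrictions are less than $E_0$. So $P_n>0$ for $n\ge0$. The ratio of the coordinates of $A_n(x)^{-1}e_1$ is $\zeta_n=P_{n-2}(x+\alpha)/P_{n-1}(x)$. From $\det A_n=1$ we get $\zeta_{n+1}-\zeta_n=1/(P_n(x)P_{n-1}(x))>0$.

### 5.1 A convex measure of growth

Put $A_{-n}(z)=A_n(z-n\alpha)^{-1}$. For $\lambda>2\pi|\operatorname{Im}z|$, define
$$H_\lambda(z)=\sum_{n\in\mathbb Z}e^{-2\lambda|n|}A_n(z)^*A_n(z)\ \ge I.$$
The series converges locally uniformly, by (10), unique ergodicity and the maximum principle. Shifting the index gives
$$e^{-2\lambda|n|}H_\lambda(z)\le A_n(z)^*H_\lambda(z+n\alpha)A_n(z)\le e^{2\lambda|n|}H_\lambda(z).\tag{11}$$

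Set
$$f(\lambda,y)=\langle\log\det H_\lambda\rangle(y),\qquad g(\lambda,y)=\langle\log e_1^*H_\lambda e_1\rangle(y),$$
and abbreviate $f(\lambda)=f(\lambda,0)$ and $g(\lambda)=g(\lambda,0)$. Both functions are nonnegative, even in $y$, and nonincreasing in $\lambda$.

They are also jointly convex. Indeed, let $\operatorname{Re}\zeta=\lambda$. Then $H_\lambda=W^*W$, where $W$ is the column of blocks $e^{-\zeta|n|}A_n(z)$. By Cauchy–Binet, both $\det H_\lambda$ and $e_1^*H_\lambda e_1$ are sums of squared moduli of holomorphic functions of $(\zeta,z)$. Hence $f$ and $g$ are plurisubharmonic. They depend only on $(\operatorname{Re}\zeta,\operatorname{Im}z)$, so they are convex.

Writing $(16r,r)=8r\,(1,\tfrac18)+(1-8r)\big(\tfrac{8r}{1-8r},0\big)$, we conclude that for small $r$,
$$f(16r,r)\le f(8r)+1,\qquad g(16r,r)\le g(8r)+1.\tag{12}$$

We also use an elementary fact about positive matrices:
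$$0<H\le H'\quad\Longrightarrow\quad H'\le\frac{\det H'}{\det H}\,H.\tag{13}$$

### 5.2 A large partial quotient forces growth

**Proposition 6.** *There are $\tau\in(0,1)$ and $a_*$ such that, whenever $k\ge a_*$ and $a_{k+1}\ge a_*$,*
$$f(\tau/q_k)-f(16/q_k)\ge\tau a_{k+1}.$$

*Proof.* Suppose not. Then there is a sequence of pairs $(k,\tau)$ along which, with $q=q_k$, $r=1/q$ and $a=a_{k+1}$,
$$q\to\infty,\quad a\to\infty,\quad\tau\to0,\quad D:=1+f(\tau r)-f(16r)=o(a).$$
All limits below are taken along this sequence. Put $h=q\alpha-p_k$, so that $|h|\le r/a$.

We build a bounded, slowly varying model $T$ of $A_q$. We then show that $T$ is asymptotically neither hyperbolic nor elliptic, which contradicts (10).

*Step 1: the model.* Let $B$ factor $H_{16r}$ on the lines $\operatorname{Im}z=\pm r$, normalized so that $B(0)$ is positive definite. The function $\overline{B(\bar z)}$ is a factor with the same normalization. By uniqueness, $B$ is real on $\mathbb R$. Put $\hat B=B/\sqrt{\det B}$ and
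$$T_j(z)=\hat B(z+jh)A_{jq}(z)\hat B(z)^{-1},\qquad T=T_1,\qquad t=\operatorname{tr}T.$$
Then $T_j(z)=T(z+(j-1)h)\cdots T(z)$, and $T(x)\in SL(2,\mathbb R)$ for real $x$. By Lemma 3, $\|T_j\|$ and $t$ are $1$-periodic.

An invertible $2\times2$ matrix satisfies $\|M/\sqrt{\det M}\|^2=\|M\|\|M^{-1}\|$. So (11) and the maximum principle give $\|T\|\le e^{16}$ on the strip. By Cauchy's estimate,
$$\|T(z+jh)-T(z)\|\le Cj/a\qquad(|\operatorname{Im}z|\le r/2,\ j\ge0).\tag{14}$$

The maximum principle, applied to finite truncations of $WB^{-1}$ with $\zeta=16r$, shows that $B^*B\ge H_{16r}$ inside the strip. The function $\log\det B^*B$ is bounded, harmonic and periodic. Its mean on every horizontal line therefore equals $f(16r,r)$.

On $\mathbb R$, define
$$\xi=\log\frac{\det B^*B}{\det H_{16r}}+\log\frac{\det H_{\tau r}}{\det H_{16r}}.$$
Then $\int_0^1\xi\le2D$ by (12), and $e^{-\xi}H_{\tau r}\le B^*B\le e^\xi H_{\tau r}$ by (13). Applying (11) with $\lambda=\tau r$, we obtain
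$$\int_0^1\log\|T_j(x)\|\,dx\le\tau j+2D.\tag{15}$$

*Step 2: for each $\varepsilon>0$, the measure of $\{x\in[0,1]:|t(x)|\ge2+\varepsilon\}$ tends to zero.*

The matrices in $SL(2,\mathbb R)$ with norm at most $e^{16}$ and $|\operatorname{tr}|\ge2+\varepsilon$ form a compact set of hyperbolic matrices. By the invariant cone criterion, there is $c>0$ such that any product of $j$ matrices, all within distance $c$ of a single member of this set, has norm at least $ce^{cj}$.

Take $j=\lfloor c'a\rfloor$ with $c'>0$ small. By (14), $\|T_j(x)\|\ge ce^{cj}$ whenever $|t(x)|\ge2+\varepsilon$. Elsewhere $\|T_j(x)\|\ge1$. The right side of (15) is $o(j)$, so the claim follows.

*Step 3: for each $\varepsilon>0$, the measure of $\{x\in[0,1]:|t(x)|\le2-\varepsilon\}$ tends to zero.*

Regard $w(z)=[B(z)e_1]$ as a meromorphic function, with spherical derivative $w^\#=|w'|/(1+|w|^2)$. Then $\Delta\log|Be_1|^2=4(w^\#)^2$.

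The mean $\Gamma=\langle\log|Be_1|^2\rangle$ is even and convex. By (12) and (13),
$$\Gamma(r-)-\Gamma(0)\le g(16r,r)-g(16r)\le1+f(8r)-f(16r)\le D.$$
Hence $\Gamma'(r/2)\le2D/r$, and
$$\int_{-r/2}^{r/2}\int_0^1(w^\#)^2\,dx\,dy\le D/r.$$

Fix an integer $J$. Let $\Omega(x)$ be the integral of $(w^\#)^2$ over the disc of radius $2J|h|$ centred at $x$. For large $a$, we get $\int_0^1\Omega\le4J|h|D/r\le4JD/a$, which tends to zero.

Dufresnoy's inequality [H, Theorem 6.1] states that if $\iint(w^\#)^2\le\Omega<\pi$ on a disc of radius $\varrho$, then $(\varrho w^\#)^2\le\Omega/(\pi-\Omega)$ at its centre. Apply it with $\varrho=J|h|$ at each point between $x$ and $x+Jh$. Outside a set of $x$ of measure $o(1)$, the lines $w(x+jh)$, $j\le J$, are then within $o(1)$ of $w(x)$.

For such $x$, (14) shows that $T(x)^{-j}w(x)$ is within $o(1)$ of
$$T_j(x)^{-1}w(x+jh)=[B(x)A_{jq}(x)^{-1}e_1],\qquad1\le j\le J.$$
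By (O), consecutive lines on the right bound arcs of $\mathbb{RP}^1$ with disjoint interiors. The angles between them therefore add up to at most $\pi$.

If $|t(x)|\le2-\varepsilon$, then by compactness $T(x)^{-1}$ moves every real line by an angle of at least some $c(\varepsilon)>0$. For $J>2+\pi/c(\varepsilon)$ this is incompatible with the bound $\pi$. The claim follows.

*Step 4: the contradiction.* The function $t^2-4$ is holomorphic, periodic and uniformly bounded on the strip. By Steps 2 and 3, $\langle|t^2-4|\rangle(0)\to0$. Hardy's convexity theorem says that $\log\langle|t^2-4|\rangle(y)$ is convex. So $\langle|t^2-4|\rangle(r/2)\to0$ as well.

If $M\in SL(2,\mathbb C)$ has trace $\pm2$ and $\|M\|\le e^{16}$, then $\|M^J\|\le CJ$ with an absolute constant $C$. Compactness and (14) therefore give, for each fixed $J$,
$$\limsup\ \langle\log\|T_J\|\rangle(r/2)\le\log(CJ).$$

On the other hand, $\langle\log\|T_j\|\rangle(r/2)$ is subadditive in $j$. It differs from $\langle\log\|A_{jq}\|\rangle(r/2)$ by an amount bounded in $j$. By (10),
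$$\langle\log\|T_J\|\rangle(r/2)\ge JqL(r/2)=\pi J.$$
For large $J$ this is a contradiction. ∎

### 5.3 Conclusion

By (2), there is $C_1\ge8$ such that $\|A_n\|_0\le\exp(C_1|n|/q_k+C_1S_k)$ for all $n\in\mathbb Z$ and $k\ge1$. Put $\lambda_k=2C_1/q_k$, and enlarge $a_*$ so that $a_*\ge2C_1/\tau$.

The increments $f(\lambda_{j+1})-f(\lambda_j)$ are nonnegative. If $j\ge a_*$ and $a_{j+1}\ge a_*$, then $\lambda_{j+1}\le\tau/q_j$ and $\lambda_j\ge16/q_j$, so the increment is at least $\tau a_{j+1}$ by Proposition 6. Summing, with constants now allowed to depend on $\alpha$, we get
$$f(\lambda_k)\ge\tau S_k-Ck.\tag{16}$$

Since $S_k\le q_k$, the terms with $|n|>q_k^2$ contribute at most $Cq_k$ to $\|H_{\lambda_k}\|_0$. Hence, for $k\ge2$,
$$f(\lambda_k)\le C\log q_k+4\int_0^1\max_{|n|\le q_k^2}\log\|A_n(x)\|\,dx.\tag{17}$$

We bound this integral by a standard computation from Kotani theory (compare [DS]). Let $0<\varepsilon\le\frac12$. The half-line Weyl function provides a continuous periodic solution of
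$$m(x+\alpha)=E_0+i\varepsilon-v(x)-1/m(x),\qquad\operatorname{Im}m\ge\varepsilon,\quad|m|\le C/\varepsilon.$$
The cocycle at $E_0+i\varepsilon$ sends $(m(x),1)^T$ to $m(x)\,(m(x+\alpha),1)^T$. So $\int_0^1\log|m|\le\mathcal L(E_0+i\varepsilon)$.

The real matrix $A(x)$ acts isometrically on the hyperbolic upper half-plane, and sends $m(x)$ to $m(x+\alpha)-i\varepsilon$. The distance from this point to $m(x+\alpha)$ is
$$\varphi(x)=\log\frac{|m(x)|^2\operatorname{Im}m(x+\alpha)}{\operatorname{Im}m(x)}\ge0,\qquad\text{so}\quad\int_0^1\varphi\le2\mathcal L(E_0+i\varepsilon).$$
We have $\operatorname{dist}(i,Mi)=2\log\|M\|$ for $M\in SL(2,\mathbb R)$, and $\operatorname{dist}(i,m)\le C\log(1/\varepsilon)$. The triangle inequality gives
$$2\log\|A_n(x)\|\le C\log(1/\varepsilon)+\sum_{|j|\le|n|}\varphi(x+j\alpha).$$
Combining this with (1), (16) and (17), we obtain
$$S_k\le C\big(\log q_k+\log(1/\varepsilon)+q_k^2\,\mathcal L(E_0+i\varepsilon)\big).\tag{18}$$

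Now suppose that $\mathcal N$ is $\gamma$-Hölder, with $0<\gamma\le1$. Since $\mathcal L(E_0)=0$, a dyadic decomposition of (9) gives $\mathcal L(E_0+i\varepsilon)\le C\varepsilon^\gamma$. Take $\varepsilon=q_k^{-2/\gamma}$ in (18). By (1) and concavity of the logarithm,
$$S_k\le C\log q_k\le Ck\log(1+S_k/k).$$
Thus $S_k/k$ is bounded. This completes the proof of Theorem A. ∎

**Remark.** By (18), there is $c>0$ such that $\mathcal L(E_0+ie^{-cS_k})\ge q_k^{-2}$ whenever $k\ge2$ and $S_k/\log q_k$ is sufficiently large. So the exponential dependence on $S_k$ in Theorem C is not an artefact of the proof.
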